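\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{defn}[prop]{Definition}
\newtheorem{notation}[prop]{Notation}
\newtheorem{example}[prop]{Example}
\newtheorem{construction}[prop]{Construction}
\newtheorem{remark}[prop]{Remark}

\newcommand{\lag}{\mathsf{Lag}}
\newcommand{\Fill}{\mathsf{Fill}}
\newcommand{\Sh}{\mathsf{Sh}}
\newcommand{\Mod}{\mathsf{Mod}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cofib}{\operatorname{cofib}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\del}{\partial}
\newcommand{\ww}{\mathsf{w}}
\def\RR{\mathbb R}\def\CC{\mathbb C}\def\ZZ{\mathbb Z}\def\SS{\mathbb S}
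\def\cB{\mathcal B}\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cF{\mathcal F}
\def\cG{\mathcal G}\def\cH{\mathcal H}\def\cK{\mathcal K}\def\cL{\mathcal L}
\def\cR{\mathcal R}\def\cT{\mathcal T}\def\cW{\mathcal W}
\def\fc{\mathfrak c}\def\ff{\mathfrak f}\def\fg{\mathfrak g}
\def\fh{\mathfrak h}\def\fs{\mathfrak s}

\title[Lagrangian cobordisms in polarized Weinstein manifolds]{Lagrangian cobordisms recover the wrapped Fukaya categories of polarized Weinstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Nadler and Tanaka for stably polarized Weinstein manifolds with subanalytic core and stop: the $\infty$-category of Lagrangian cobordisms is linear over a commutative ring spectrum $\cL$, and extending scalars to $\ZZ$ turns it into the partially wrapped Fukaya category.

We also compute the theory before extending scalars. The ring $\cL$ is a Thom spectrum. It is $MSO$ for the graded Pin branes of Floer theory, and it is the sphere spectrum for framed branes. The cobordism category itself is, up to idempotent completion, the category of compact objects among sheaves of $\cL$-modules with a prescribed microsupport.
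\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a Weinstein manifold, let $\ff\subset\del_\infty M$ be a stop, and let $\Lambda$ be the union of the core of $M$ and the cone on $\ff$. Nadler and Tanaka~\cite{NT} organized the exact branes in the stabilizations of $M$, and the Lagrangian cobordisms between them, into a stable $\infty$-category $\lag_\Lambda(M)$. No holomorphic curve enters its definition.

They conjectured that it nevertheless determines the partially wrapped Fukaya category $\cW(M,\ff)$. It should be linear over the ring spectrum $\cL$ of endomorphisms of a point, and it should become $\cW(M,\ff)$ after tensoring down to $\ZZ$; see \cite[\S1]{NT} and \cite[Conjecture~1]{T18}. Tanaka~\cite{T18} proved that the two categories have the same generators. In this paper we compute the morphisms.

\begin{theorem}\label{thm:vague}
The Nadler--Tanaka conjecture holds for stably polarized Weinstein manifolds with subanalytic core and stop.
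\end{theorem}

The precise statement is Theorem~\ref{thm:main}. We first fix our hypotheses.

\begin{notation}
Throughout, $M$ is a connected Weinstein manifold of finite type and dimension $2m$, with properly embedded cocores. The stop $\ff$ is closed and is a finite union of isotropic submanifolds. We fix a \emph{stable polarization}, that is, a real vector bundle $\eta$ and a stable isomorphism $TM\cong\eta\otimes\CC$. Every Lagrangian $L$ in a stabilization of $M$ then has a Gauss map $L\to U/O$.
\end{notation}

\begin{notation}
A \emph{brane convention} is a map $\cB\to U/O$ of connected infinite loop spaces. A $\cB$-brane is equipped with a lift of its Gauss map to $\cB$. When $\cB$ is a point we speak of \emph{framed} branes. We let $R^\cB$ be the Thom spectrum of
\[
\Omega\cB\to\Omega(U/O)\simeq\ZZ\times BO .
\]
It is an $E_\infty$ ring. If $\cB$ is $2$-connected, the Thom class is a ring map $R^\cB\to H\ZZ$.
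\end{notation}

\begin{theorem}\label{thm:main}
Let $(M,\ff)$ and $\cB$ be as above.
\begin{enumerate}
\item The ring spectrum $\cL^\cB=\End_{\lag^\cB_{pt}(pt)}(pt)$ is equivalent to $R^\cB$, and $\lag^\cB_\Lambda(M)$ is linear over it.
\item Suppose that $M$ is real analytic, $\Lambda$ is subanalytic, and $\cB$ is $2$-connected. Then there is an equivalence
\[
\lag^\cB_\Lambda(M)\otimes_{\cL^\cB}H\ZZ\;\simeq\;\operatorname{Tw}\cW(M,\ff),
\]
where $\cW$ is graded and oriented using the polarization. It takes each cocore and each linking disk to a shift of itself.
\end{enumerate}
\end{theorem}

Here the left side is generated under finite colimits and shifts by the images of branes in $(\Ind\lag)\otimes_{\cL}H\ZZ$. The hypotheses on $(M,\ff)$ are those under which Ganatra, Pardon and Shende~\cite{GPS3} identified $\cW(M,\ff)$ with microlocal sheaves.

\begin{example}
A grading and a relative Pin structure amount to a lift of the Gauss map to the $2$-connected cover of $U/O$, whose loop space is $BSO$. So for the usual branes of Floer theory, $\cL=MSO$. For branes with only a grading, $\cL=MO$. For framed branes, $\cL$ is the sphere spectrum $\SS$.
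\end{example}

We deduce Theorem~\ref{thm:main} from a description of $\lag$ itself, which needs no analyticity. We will see in Lemma~\ref{lem:cotangent} that for large $N$ the contactization of $M\times\CC^N$ is a jet space $J^1B$. Let
\[
\fg=\Lambda\times\RR^N\times\{0\}\subset J^1B,
\]
and let $\cT_\fg$ be Tamarkin's category of sheaves of spectra on $B\times\RR$ with microsupport in $\fg$ (Section~\ref{sec:sheaves}).

\begin{theorem}\label{thm:sheaves}
There is an equivalence, natural in $\cB$,
\[
\Ind\lag^\cB_\Lambda(M)\;\simeq\;\cT_\fg\otimes\Mod_{R^\cB}.
\]
\end{theorem}

\begin{remark}
The conjecture in \cite{T18} is stated for all Liouville manifolds. We do not treat those that are not Weinstein or not stably polarizable. Some topological hypothesis is needed for any lift of $\cW$ to the sphere spectrum~\cite{Ward}. We also do not compare our equivalence with the Floer-theoretic pairing of \cite{T16a}, nor our $\cL$-linear structure with the action on homotopy categories constructed in \cite{T18}.
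\end{remark}

\subsection{Applications of the results}
Nadler and Tanaka predicted that $\cL$ is connective, with $\pi_0\cL=\ZZ$ for graded Pin branes and $\pi_0\cL=\ZZ/2$ without Pin structures. Theorem~\ref{thm:main} confirms both predictions. It also identifies the remaining homotopy groups with the oriented and unoriented bordism groups.

\begin{example}
Let $D$ and $D'$ be cocores or linking disks, in the setting of Theorem~\ref{thm:main}(2). The framed cobordisms from $D$ to $D'$ form a spectrum $E$ whose integral homology is $HW^{-*}(D,D')$, up to a shift. Thus $E$ is a stable homotopy refinement of wrapped Floer cohomology, defined by embedded Lagrangians alone. The spectrum of graded Pin cobordisms from $D$ to $D'$ is $E\otimes MSO$.
\end{example}

\begin{example}
If $\dim M\le6$, then $M$ has the homotopy type of a $3$-complex. So any choice of grading and orientation data for $\cW$ comes from a stable polarization. In these dimensions the polarization hypothesis costs nothing once $2c_1(M)=0$.
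\end{example}

\subsection{Remarks on the proofs}
We never classify cobordisms directly. We construct an exact functor $\Phi$ from branes to sheaves, and we show that it is full and detects zero objects. Both properties can be tested on one brane at a time.

\subsubsection{Changing coordinates.}
A stabilization of $M$ is subcritical, so the $h$-principle turns it into a cotangent bundle. All the symplectic topology of $M$ is then stored in the stop. The same is true of a framed brane $L$: its stabilization is carried by a contact transformation to a flying saucer. The transformation moves the stop to an uncontrolled position, but our arguments apply to every position. In the new coordinates, raising the upper sheet of a saucer produces a cosheaf with values in $\Ind\lag$. This cosheaf inverts $\Phi$ on $L$. Other brane conventions follow by cutting a saucer into contractible pieces.

\subsubsection{Earlier work.}
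The closest results on $\lag$ are Tanaka's generation theorem~\cite{T18} and his exact functors to modules over Fukaya categories~\cite{T16a,T16b}. The stable flexibility of Weinstein manifolds goes back to Eliashberg and Gromov~\cite{EG}. Doubling a Lagrangian is Guillermou's idea~\cite{Gui}; it is used for sheaves in \cite{NS,GPS3} and for generating functions in \cite{ACGK}. Courte and Ekholm~\cite{CoE} observed that doubles are flexible. The functor $\Phi$ is built from the sheaf quantization of \cite{Gui,JT,Li}. Thom spectra enter through Jin's theorem~\cite{Jin}, and they play a parallel role in Floer homotopy theory~\cite{PS}.

\section{Preliminaries}

\subsection{Geometric set-up and notation}
We follow the conventions of \cite{T18}. Give $\CC$ the Liouville form $\frac12(p\,dq-q\,dp)$, and put
\[
M_n=M\times\CC^n,\qquad\Lambda_n=\Lambda\times\RR^n .
\]
The Liouville field is $Z$, and $c\cdot x$ is the image of $x$ under its flow for time $\log c$. A brane is a properly embedded Lagrangian, conical at infinity, with a primitive that vanishes near infinity and with a $\cB$-structure. As in \cite{T18}, a factor $T^*\RR$ may be used in place of a stopped factor $\CC$.

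\begin{construction}[Products]\label{con:product}
Let $L$ and $K$ be branes in two Liouville manifolds, and let $f$ be the primitive of $L$. Choose proper functions $s,s'\geq0$ on the two manifolds. We ask that where these are at least $1$, they are homogeneous of degree one and the branes are conical with zero primitive. Let $\rho$ be a convex smoothing of $\max(1,\delta s)$, with $\delta$ small. Along the ends of $K$, replace $(x,y)\in L\times K$ by
\[
\bigl(\rho(s'(y))\cdot x,\ y'\bigr),
\]
where $y'$ is the image of $y$ under the Hamiltonian flow of $s'$ for time $-\rho'(s'(y))f(x)$. The new primitive is $(\rho-s'\rho')f$, which vanishes for large $s'$. Make the symmetric change along the ends of $L$. The two changes alter disjoint regions, and the result is a brane $L\otimes K$. It depends smoothly on $L$ and $K$; compare \cite{GPS2}.

The stabilization $L^\diamond$ is the case $K=i\RR$, $s'=p^2$. Only the first change is then needed, and one $\rho$ serves for all $L$. Near $p=0$, the stabilization is the ordinary product.
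\end{construction}

\subsection{The infinity-category of Lagrangian cobordisms}
Let $F=\RR$, and write $(t,\tau)$ for coordinates on $T^*F^d$.

\begin{defn}\label{def:avoid}
A \emph{cube} is a brane $P\subset M_n\times T^*F^d$ which, for $|t_i|\gg0$, is the product of a brane with the zero section in $t_i$. The conditions at infinity are imposed in the directions other than $t$. The cube is \emph{avoiding} if, at every point of $\del_\infty P$ lying over $\Lambda_n$, we have $\tau\ne0$ and $\tau_i\geq0$ for all $i$.
\end{defn}

Objects are avoiding cubes with $d=0$, and morphisms are avoiding cubes with $d=1$. We index higher simplices as follows. A $d$-simplex is an avoiding cube which, over $t_i\gg0$, is constant in $t_1,\dots,t_{i-1}$. Its $i$th face lies over $t_i\ll0$ for $i\geq1$, and its $0$th face lies over $t_1\gg0$. The $\infty$-category $\lag=\lag^\cB_\Lambda(M)$ is the union over $n$ under stabilization.

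\begin{remark}
The requirement $\tau\neq0$ says that cobordisms, like objects, avoid the stop of the ambient manifold. It plays the role of the uniform distance bound in \cite{NT}. Without some such condition, an isotopy could cross the stop in the forbidden direction by pausing at the moment of crossing.
\end{remark}

\begin{construction}[Diagrams from families]\label{con:diagram}
Fix $\beta:F\to[0,1]$, equal to $0$ near $-\infty$ and to $1$ near $+\infty$, with $\beta'>0$ where $0<\beta<1$. Given a chain $c_0\le\dots\le c_d$ in an ordered convex set, put
\[
c^{(0)}=c_0,\qquad c^{(i)}=(1-\beta(t_i))\,c^{(i-1)}+\beta(t_i)\,c_i .
\]
The function $c^{(d)}$ on $F^d$ is nondecreasing in each variable and is compatible with faces. A smooth family of branes $L_c$ has a Lagrangian suspension along $c^{(d)}$, and suspensions are embedded. If these suspensions are avoiding, they define a functor to $\lag$ from the poset of those $c$ for which $L_c$ is an object. Degenerate simplices can be ignored, by \cite[Theorem~1.1]{T16c}.
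\end{construction}

We import the following facts from \cite{NT}; they are recalled in \cite[\S2]{T18}. They hold for any space $\cB$ over $U/O$.
\begin{enumerate}[(L1)]
\item $\lag$ is a stable $\infty$-category.
\item A brane disjoint from $\Lambda_n$ is a zero object. A morphism whose boundary at infinity has no point over $\Lambda_n$ is an equivalence. In particular, an isotopy through objects gives an equivalence.
\item The fiber of a morphism $Q$ is obtained by regarding $F$ as a stabilization direction and bending both collars down to $\tau=-\infty$. The fiber square is made from $Q$ by operations in the stabilization and cobordism coordinates, which leave the $M$ coordinate untouched. (See also \cite[\S2.3.2]{T16b}.)
\end{enumerate}

Call a family of branes over $[0,1]^2$ \emph{split} if its suspension along $(\beta(t_1),\beta(t_2))$ is avoiding and has $\tau_1\tau_2=0$ at all points at infinity over $\Lambda_n$. Construction~\ref{con:diagram} turns a split family into a square in $\lag$.

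\begin{lemma}\label{lem:split}
The square of a split family is a pushout.
\end{lemma}

\begin{proof}
Let $P$ be the suspension. Carry out the construction of (L3) in the variable $t_1$, with $M\times T^*F$ in place of $M$. This gives a morphism between the fiber squares of two parallel edges of $P$. Its component on the fibers is $P$ with the collars in $t_1$ bent down. So the total fiber of the square is the brane $C$ obtained by bending the collars down in both variables. We must show that $C$ is a zero object.

Consider a point of $\del_\infty C$ over $\Lambda_n$. There are three possibilities.
\begin{itemize}
\item It comes from $P$. Then $(\tau_1,\tau_2)$ lies on an open coordinate half-axis.
\item It lies on a bent collar, over a point where an edge of $P$ meets the stop. Then one $\tau_i$ is positive and the other is smaller, because the bent collars may be taken to rise arbitrarily little above the zero section.
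\item It lies at the far end of a bent collar. Then some $\tau_i$ is negative.
\end{itemize}
In no case is $\tau_1=\tau_2\geq0$. So $C$ meets $\Lambda_n\times\{\tau_1=\tau_2\geq0\}$ in a compact set. Translate $C$ by $-(c,c)$ in $\tau$, for large $c$, and cut the translation off outside a sufficiently large compact set. This compactly supported isotopy makes $C$ disjoint from $\Lambda_n\times\{\tau=0\}$. Now apply (L2).
\end{proof}

\subsection{Sheaves}\label{sec:sheaves}
Sheaves take values in spectra; see \cite{KS,JT,Kuo} for their microlocal theory. Let $B$ be a manifold, and let $Y=B\times\RR_z$, with $\zeta$ dual to $z$. Identify $V=J^1B$ with $\{\zeta>0\}\subset S^*Y$, so that the jet $j^1g$ is the microsupport of $\SS_{\{z<g\}}$. For functions $f\le g$ we write
\[
[f,g)=\SS_{\{f\le z<g\}}=\cofib\bigl(\SS_{\{z<f\}}\to\SS_{\{z<g\}}\bigr).
\]
For an open set $\Omega\subset V$, let $\cD(\Omega)$ be the left orthogonal of the sheaves whose microsupport misses $\Omega$. Tamarkin's category is $\cT=\cD(V)$.

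For a closed set $\fh\subset V$, let $\Sh^\fh(Y)$ consist of the sheaves whose microsupport meets $V$ inside $\fh$. It is closed under limits and colimits. The left adjoint $\ww$ of its inclusion is the quotient by $\cD(V\setminus\fh)$. We put
\[
\cT_\fh=\cT\cap\Sh^\fh(Y)\simeq\cD(V)/\cD(V\setminus\fh).
\]
We use the following results.
\begin{enumerate}[(S1)]
\item A \emph{lens in $\Omega$} is a sheaf $[g,g+a)$, where $g$ and $a\geq0$ are $C^1$, the support of $a$ is compact, and $j^1_x(g+sa)\in\Omega$ for all $x\in\supp a$ and $s\in[0,1]$. Lenses in $\Omega$ lie in $\cD(\Omega)$, and the smooth ones generate it \cite{GV,Zhang}. Since $[g,g+a)=\colim\,[g_n,g_n+a)$ when $g_n$ increases to $g$, it is enough to use generic $g$.
\item A sheaf lies in $\cT$ exactly when it is unchanged by convolution with $\SS_{[0,\infty)}$. Such sheaves have microsupport in $\{\zeta\geq0\}$. They include all compactly supported sheaves with microsupport in $V$ \cite{Tam}.
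\item A compactly supported contact isotopy $\phi_s$ acts on sheaves by equivalences $\phi_{s*}$. The family $\phi_{s*}\cF$ is the unique extension of $\cF$ with microsupport in the movie of the microsupport of $\cF$ \cite{GKS,Kuo}.
\item The categories $\cD$ satisfy a K\"unneth formula \cite{Zhang}. Consequently, an object of Tamarkin's category of $B\times\RR^k$ is pulled back from $B$ if its microsupport in $\{\zeta>0\}$ has zero covector along $\RR^k$. So the projection induces an equivalence $\pi_!:\cT_{\fh\times\RR^k}\simeq\cT_\fh$.
\item There is a local system $\cK$ of invertible stable categories on $U/O$, classified by the delooped $J$-homomorphism. Microsheaves along a smooth Legendrian in a jet space are the sections of the pullback of $\cK$ by the Gauss map. The identification is compatible with products by zero sections and by cotangent fibers. We normalize it so that, on a graph $j^1g$ with its standard framing, the unit section is $\SS_{\{z<g\}}$ \cite{Jin,NS}.
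\item Let $P\subset T^*(C\times\RR_{>0})$ be an embedded exact filling of a compact Legendrian in $J^1C$, and let $\widehat P$ be its Legendrian lift. Consider the sheaves on $C\times\RR_{>0}\times\RR$ with microsupport in $\widehat P$ that vanish when the second coordinate is small. Microlocalization is an equivalence from these to microsheaves on $\widehat P$.
\end{enumerate}
The last item is Guillermou's quantization theorem~\cite{Gui}. It is stated in this geometry in \cite[Theorem~1.2]{Li}, for modules over a ring. Its proof, which forms a thin double and separates the two copies by (S3), is carried out for spectra in \cite{JT}.

\begin{lemma}\label{lem:generic}
Suppose the closed set $\fh$ is a countable union of isotropic submanifolds.
\begin{enumerate}
\item For smooth $f$, the jet $j^1(f+c)$ misses $\fh$ for almost every constant $c$.
\item Consider smooth $f\le g$ such that $g-f$ has compact support and $j^1f$ and $j^1g$ miss $\fh$. The objects $\ww[f,g)$ are compact in $\Sh^\fh(Y)$, and they generate $\cT_\fh$.
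\end{enumerate}
\end{lemma}

\begin{proof}
A point of $j^1(f+c)$ on an isotropic submanifold is a critical point of $z-f$ on that submanifold, with value $c$. So (1) follows from Sard's theorem.

For $\cG\in\Sh^\fh(Y)$, the definition of microsupport gives $\mathcal{H}om(\SS_{\{z<g\}},\cG)=\cG_{\{z\le g\}}$, and likewise for $f$. Hence
\[
\hom([f,g),\cG)=\Gamma_c(\{f<z\le g\};\cG),
\]
which commutes with colimits in $\cG$. Generation follows from (1) and (S1).
\end{proof}

\section{Fillings and saucers}

\subsection{A chart}

\begin{lemma}\label{lem:cotangent}
For large $N$, the manifold $X=M_N$ is Liouville homotopic to the convex completion of $T^*\overline B$, where $\overline B$ is a compact connected manifold with boundary, with interior $B$. There is a contactomorphism $X\times\RR\cong J^1B$ respecting the stable polarizations.
\end{lemma}

\begin{proof}
Let $\overline B$ be the disk bundle of a vector bundle of large rank over the Weinstein domain of $M$, chosen so that $TB$ is stably $\eta$. Then $B$ has a proper Morse function with finitely many critical points, all of index at most $m$. Let $\xi$ be a small gradient-like field for it. Adding the differential of $p(\xi)$ to the canonical form $\lambda$ gives a subcritical Weinstein structure on $T^*B$. This is the convex completion of $T^*\overline B$.

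The manifold $T^*B$ is the total space of a vector bundle over $M$. The stable isomorphism $T(T^*B)\cong\eta\otimes\CC\cong TM$ trivializes this bundle, since its rank is large. We obtain a diffeomorphism $M_N\cong T^*B$, together with a homotopy of almost symplectic structures that matches the polarizations.

Two subcritical Weinstein structures in dimension greater than four are Weinstein homotopic along any given homotopy of almost symplectic structures \cite[Theorem~14.3]{CE}. So there is a symplectomorphism $X\cong T^*B$, respecting the polarizations, under which the Liouville form $\theta$ differs from $\lambda$ by an exact form. It lifts to the contactizations.
\end{proof}

From now on we fix such an identification. In Sections 3 to 5 we use only its existence, so for $M=pt$ we may take $N=0$ and $B=pt$. Put
\[
B_k=B\times\RR^k,\qquad Y_k=B_k\times\RR,\qquad V_k=J^1B_k,\qquad\fg_k=\fg\times\RR^k .
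\]
The set $\fg_k$ is closed and is a finite union of isotropic submanifolds.

Write $(q,p)$ for the middle coordinate of $X\times\CC\times\CC^k$, and $w$ for the last $k$ coordinates. On the half-space $q>0$, put $r=q^2/2$ and $z=p/q$. Then $\frac12(p\,dq-q\,dp)=-r\,dz$. Rescale the other coordinates by the Liouville flow, and add $\frac12\sum\operatorname{Re}w_j\operatorname{Im}w_j$ to $z$. This identifies the half-space with the symplectization
\[
\bigl(V_k\times\RR_{>0},\ r(\lambda-dz)\bigr),
\]
and it identifies $\Lambda_{N+1+k}\cap\{q>0\}$ with the cone on $\fg_k$.

The symplectization is also $T^*(B_k\times\RR_{>0})$, with $z$ dual to $r$. A brane in it with primitive $f$ therefore has a front, namely the multivalued function $u=f+rz$ on $B_k\times\RR_{>0}$. For a cube, $u$ also depends on $t$, and $\tau=\del_tu$.

\subsection{Fillings}
A cube is a \emph{filling} if both it and its boundary at infinity lie in $\{q>0\}$. Stabilization preserves fillings. Let $\Fill$ be the $\infty$-category presented by the simplices that are fillings, after inverting the edges that have no point at infinity over the stop.

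We will push all simplices into $\Fill$ by a flow. Let $\fc$ be the core of $X$, and let $X^o$ be a Liouville domain containing $\fc$ in its interior. Choose a proper function $\nu\geq0$ that vanishes exactly on $X^o$ and has $Z\nu>0$ elsewhere. On $X\times\CC\times\CC^k\times T^*F^d$, let $\kappa$ be homogeneous of degree $\frac12$ and equal to $1$ on
\[
\Sigma=\{\nu+|w|^2+|\tau|^2+q^2+p^2=1\}.
\]
Where $\kappa$ is small, replace it by a nondecreasing function of itself, so that it becomes smooth and positive.

\begin{lemma}\label{lem:flow}
The Hamiltonian flow of $p\kappa$ has the following properties.
\begin{enumerate}
\item It satisfies $\dot q\geq\kappa$. It preserves $\{p=0\}$, and there it changes only $q$.
\item At infinity, every trajectory outside $\fc\times\{-1\}\times F^d$ approaches $\fc\times\{1\}\times F^d$.
\item For $k=d=0$, there is a contactomorphism $\Sigma\setminus(\fc\times\{-1\})\cong V$. It takes the stop to $\fg$, and it takes $\fc\times(S^1\setminus\{-1\})$ to $\fc\times\RR$.
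\end{enumerate}
\end{lemma}

\begin{proof}
The Hamiltonian vector field is $\kappa\del_q+pX_\kappa$, and $p\,\del_p\kappa\geq0$. This gives (1).

Let $Z'$ be the Liouville field of the factors other than $\CC$. By Euler's identity, the derivative of $q/\kappa$ along the flow, at a point of $\Sigma$, is
\[
1+p\,\del_p\kappa-q\,\del_q\kappa=2p\,\del_p\kappa+2Z'\kappa .
\]
This is a positive multiple of $2p^2+Z'(\nu+|w|^2+|\tau|^2)$. So it is nonnegative, and it vanishes only on $X^o\times\{\pm1\}\times F^d$. On $X^o\times S^1$, with angle $\vartheta$, the induced contact vector field is
\[
-2\sin\vartheta\,\del_\vartheta-2\cos\vartheta\,Z .
\]
This proves (2).

Near $\fc\times\{1\}$, put $z=\tan(\vartheta/2)$ and replace $x$ by $\sec^2(\vartheta/2)\cdot x$. These are contact coordinates with values in $X\times\RR$. In them the stop is $\fg$, and the vector field is $-2(Z+z\del_z)$. Both flows preserve the respective stops. Conjugating one flow to the other extends the coordinates to a contactomorphism between the two basins of attraction, which gives (3).
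\end{proof}

\begin{prop}\label{prop:fill}
The functor $\Fill\to\lag$ is an equivalence.
\end{prop}

\begin{proof}
Let $K$ be a finite subcomplex of $\lag$. We may assume that its simplices all lie in the same stabilization $X\times\CC\times\CC^k$. An avoiding cube misses $\fc\times\{-1\}\times F^d$ at infinity, because $\tau=0$ there. So by Lemma~\ref{lem:flow}, for some $T$ the time-$T$ flow of $p\kappa$ takes every simplex of $K$ to a filling.

A simplex of $K\times\Delta^1$ consists of a simplex $P$ of $K$ and a chain of $0$s and $1$s. Let $c(t)$ be the function assigned to this chain by Construction~\ref{con:diagram}. Apply to $P$ the time-$T$ flow of $c(t)\,p\kappa$. Since $\kappa$ is even in each $\tau_i$, this is compatible with collars and faces. On $\{p=0\}$ the flow changes only $q$, so it preserves the avoiding condition, and it preserves edges that miss the stop. It never decreases $q$, so it preserves fillings.

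We have deformed $K$ into $\Fill$ by a natural equivalence, and $K\cap\Fill$ stays in $\Fill$ throughout. Both categories are filtered colimits of the categories presented by their finite subcomplexes. The proposition follows.
\end{proof}

\subsection{Saucers}\label{sec:saucers}
Let $W$ be a manifold. A \emph{profile} is a smooth function $H(x,r)$ on $W\times\RR_{>0}$ such that:
\begin{itemize}
\item $\del_rH\geq0$, and $H$ equals a function $h(x)$ for $r\geq1$;
\item $0$ is a regular value, and $\{H\geq0,\ r\le1\}$ is compact.
\end{itemize}
We write $e=\max(h,0)^{3/2}$. A statement holds for \emph{thin} profiles if it holds after the profiles involved are multiplied by any sufficiently small constant.

Fix a nondecreasing function $\chi(r)$, equal to $0$ for $r\le1$ and to $1$ for $r\geq2$. Let $g_-\le g_+$ be smooth functions with compact support in $\{h>0\}$. The \emph{saucer} $S_H(g_-,g_+)$ is the filling in the symplectization of $J^1W$ whose front has the two sheets
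\[
u_\pm=r\bigl(\pm H^{3/2}+\chi(r)\,g_\pm\bigr)\qquad\text{over }\{H\geq0\}.
\]
It is embedded, because $\del_r(u_+-u_-)>0$ where $H>0$. Its boundary at infinity is the union of the jets of $g_-\!-e$ and $g_+\!+e$. It retracts onto its upper sheet, which is a graph, and so it has a standard framing. We abbreviate $S_H(0,0)$ to $S_H$.

Now let $\phi:J^1W\to V_k$ be a contact embedding, with a brane structure on the image of the zero section. Then $\phi$ takes saucers to branes. Put $\fh=\phi^{-1}(\fg_k)$. We say that $(g_-,g_+)$ is \emph{admissible} if the boundary of the saucer misses $\fh$. We will use three observations.

\begin{enumerate}[(a)]
\item \emph{Saucers define a functor to $\Fill$ from the poset of admissible pairs.} Indeed, along a chain we have $\tau_i=r\,\del_{t_i}g_\pm^{(d)}\geq0$ at infinity. Suppose all $\tau_i$ vanish at a point. A nonnegative function has zero differential at its zeros. So by downward induction on $i$, the jet of $g_\pm^{(d)}$ at that point is the jet of one of the vertices. The point is therefore not in $\fh$.
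\item \emph{Suppose two increases of $(g_-,g_+)$ act on different sheets, or have disjoint supports. If the four vertices are admissible, they span a split family.} This follows from the same formula for $\tau$.
\item \emph{Suppose that a sheet misses $\fh$, and that we add to it a function $a\geq0$ of compact support. After a $C^1$-small change of $a$ within $\{a>0\}$, the new sheet misses $\fh$.} Indeed, the new sheet meets $\fh$ over a compact subset of $\{a>0\}$. Near that subset, add a small generic constant, using Lemma~\ref{lem:generic}.
\end{enumerate}

We also need to vary the profile. Suppose the zero section misses $\fh$, and consider finitely many saucers $S_H(0,g)$ for which $j^1g$ misses $\fh$. Order the pairs $(H,g)$ by
\[
(H,g)\le(H',g')\quad\text{if $g\le g'$, and either $H=H'$ or $H<H'$ everywhere.}
\]
In Construction~\ref{con:diagram}, use one step function for $H$ and another for $g$, and let the first reach $1$ before the second leaves $0$. Then $g^{(d)}$ is supported in $\{h^{(d)}>0\}$. At each $t$, either $H^{(d)}$ is one of the given profiles, or some $\del_{t_i}H^{(d)}$ is positive. So the suspension is smooth.

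If the profiles are thin, the lower sheet and the cusp edge miss $\fh$, and the argument of (a) applies to the upper sheet. So we again obtain a functor. By (L2), for thin profiles, $S_H$ is a zero object and $S_H(0,g)\to S_{H'}(0,g)$ is an equivalence.

A \emph{shear} is a contactomorphism induced by $z\mapsto z+c(x)$. Shears act on sheaves in the evident way.

\begin{prop}\label{prop:standard}
Let $L$ be an object of $\lag$. There are a contact embedding $\phi:J^1W\to V_k$, a brane structure on the image of the zero section, and a function $0\le a\in C_c^\infty(W)$, such that the zero section and $j^1a$ miss $\fh$, and
\[
L\simeq\phi\bigl(S_H(0,a)\bigr)
\]
for every thin profile $H$ with $\supp a\subset\{h>0\}$.

If $L$ is framed, we may take $W=B_k$, we may take $\phi$ to be a composite of a shear and a compactly supported contact isotopy, and the saucer has its standard framing.
\end{prop}

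\begin{proof}
\emph{Step 1: the double of $L$.} Say $L\subset X\times\CC^k$. Let $\gamma$ be the curve in the half-plane $q>0$ with front $u=\pm rH_0(r)^{3/2}$, where $H_0$ is a nonempty profile on a point. It is isotopic to $i\RR$ through branes whose ends avoid the real axis. The rotations in $SO(k+1)$ preserve the stop. Hence $L$ is equivalent to the filling $L\otimes\gamma$, with $\gamma$ placed in the middle coordinate.

We claim that $L\otimes\gamma$ is isotopic through fillings to a saucer along the Legendrian lift of $L$. This isotopy is allowed to cross the stop. Use $s'=r$ in Construction~\ref{con:product}. Then $L\otimes\gamma$ is the two-valued graph of the differential of
\[
\pm rH_0\bigl(r/\rho(s)\bigr)^{3/2}
\]
over the suspension of the family $r\mapsto\rho(r)\cdot L$. Where this function depends on $s$, the family is conical, and the graph is formed using the Hamiltonian flow of $s$.

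Deform the scaling factor $\rho(r)$ linearly to $\delta r$. It only decreases, so the region where the family is not conical stays inside the region where the function is independent of $s$. The two sheets stay disjoint, because they have different values of $z$ over the same point of $(X\times\CC^k)\times\RR_{>0}$, or different values of the derivative in $r$ in the conical region.

At the end, the suspension is the cone on the Legendrian lift $\widehat L$ of $\delta\cdot L$. Choose a standard neighborhood of $\widehat L$ that is invariant under translation in $z$ and is conical at infinity. The displacement along the flow of $s$ is $O(\delta)$, so for small $\delta$ the filling lies in this neighborhood. There it is the saucer $S_{H_1}$ with
\[
H_1(x,r)=H_0\bigl(r/\rho(r\,s(x))\bigr).
\]
After rescaling $r$, this is a profile, since $\rho(s)/s$ is nonincreasing. A further isotopy makes it as thin as we like.

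\emph{Step 2: the chart.} An isotopy of fillings is induced by a compactly supported contact isotopy, followed by a compactly supported Hamiltonian isotopy. The latter gives an equivalence. So $L\simeq\phi(S_{H_1})$, where $\phi$ is a contact embedding of a neighborhood $O$ of the zero section in $J^1W$, and $W$ is a relatively compact open subset of $L$.

We may replace $O$ by all of $J^1W$. Indeed, suppose an embedding of a compact set into $O$ is isotopic within $O$ to a dilation. By isotopy extension, it extends to such an embedding of any larger compact set. Exhausting $J^1W$, we obtain an embedding $J^1W\to O$ that is a dilation on a prescribed compact set. Dilations take saucers to saucers.

Now suppose $L$ is framed. Before Step~1, replace $L$ by a high stabilization. Then the compact part of $\widehat L$ can be isotoped within $\widehat L$ into any neighborhood of a compact spine whose dimension is small compared with $\dim B_k$.

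The framing is a homotopy of the tangent planes of $\widehat L$ to the horizontal planes $TB_k$. It lives in the stable range, and so it gives a bundle isomorphism $T\widehat L\to TB_k$. By the Smale--Hirsch theorem and general position, this isomorphism is homotopic to the differential of an embedding of a neighborhood of the spine into $B_k$. By the $h$-principle for Legendrian immersions \cite{EM}, the homotopy is realized by a Legendrian regular homotopy from that neighborhood to an open subset of the zero section. A generic regular homotopy is injective on the spine at all times. Near the spine it is therefore an isotopy, and it extends to a compactly supported contact isotopy of $V_k$. By construction it takes the given framing to the standard one.

Finally, any two standard neighborhoods of a Legendrian are isotopic as germs. So the thin saucer along $\widehat L$ is isotopic to a standard saucer over $B_k$. Thus $L\simeq\phi(S_{H_1})$ with $W=B_k$ and $\phi$ as required.

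\emph{Step 3: the normal form.} The boundary of $S_{H_1}$ consists of the jets of $\pm e_1$, and it misses $\fh$. Choose $a_0\geq0$ smooth, compactly supported in $\{h_1>0\}$, and $C^1$-close to $e_1$. The saucers
\[
S_{(1-s)^{2/3}H_1}(-sa_0,\,sa_0),\qquad0\le s<1,
\]
all have boundary close to that of $S_{H_1}$. So they form an isotopy through objects.

Compose $\phi$ with the shear taking the zero section to $j^1(c-a_0)$, where $c$ is a small generic constant, and put $a=2a_0$. By Lemma~\ref{lem:generic}, the new zero section misses the stop, and so does $j^1a$. We have $L\simeq\phi(S_{\epsilon H_1}(0,a))$ for all small $\epsilon$. Any two profiles have a common strict upper bound, so any other thin profile gives an equivalent object.
\end{proof}

\section{The quantization functor}

For any space $\cB$ over $U/O$, put
\[
\cR(\cB)=\colim_{\cB}\cK^{-1},
\]
the colimit being taken in presentable stable categories. The structure maps of the colimit form a section of $\cK\otimes\cR(\cB)$ over $\cB$. For a brane convention we have $\cR(\cB)\simeq\Mod_{R^\cB}$, by (S5) and the description of such colimits as modules over Thom spectra \cite[\S7]{CCRY}. The sign of $J$ is irrelevant, since inversion is an automorphism of $\cB$.

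\begin{prop}\label{prop:Phi}
There is an exact functor, natural in the space $\cB$ over $U/O$,
\[
\Phi:\lag^\cB\to\cT_\fg\otimes\cR(\cB).
\]
For framed branes, let $\phi$ be a composite of shears and compactly supported contact isotopies of $V_k$. Then
\[
\Phi\bigl(\phi S_H(g_-,g_+)\bigr)\simeq\pi_!\,\phi_*\,\ww\,[\,g_-\!-e,\ g_+\!+e),
\]
naturally in the admissible pair $(g_-,g_+)$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:fill}, it is enough to work with fillings.

\emph{Step 1: sheaves from cubes.} Let $P$ be a cube that is a filling, not necessarily avoiding. Reflecting $P$ across its collars produces an embedded filling over the torus $(S^1)^d$. The microlocalization functor for $P$ is a retract of the one for this filling, so (S6) holds for $P$.

For large $r$, in the coordinate $z=u/r$, the sheaves in (S6) are independent of $r$. We thus obtain a colimit-preserving functor
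\[
\Gamma(P;\cK)\to\Sh(Y_k\times F^d).
\]
Its values have support proper over $F^d$ and microsupport in $\del_\infty P$. Note that the $dt$-component of this microsupport is a positive multiple of $-\tau$. Tensor the functor with $\cR(\cB)$, and apply it to the section given by the brane structure. Call the result $\cF_P$.

The following statements are proved for the functor itself, so they persist after tensoring. Microlocalization commutes with restriction to collars and with pullback in $t$. Since it is an equivalence, its inverse does too, coherently. So $\cF_P$ restricts on each collar to the pullback of the sheaf of the corresponding face.

Microlocalization also commutes with the proper pushforward along a stabilization direction. Indeed, that pushforward depends only on the microlocal behavior near $p=0$ \cite[\S\S5.4, 6.3]{KS}, where $P^\diamond$ is the product of $P$ with a cotangent fiber. Hence $\cF_{P^\diamond}$ pushes forward to $\cF_P$.

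Finally, apply the construction to the suspension of a contact isotopy $\phi_s(P)$. By (S3), we get $\cF_{\phi P}\simeq\phi_*\cF_P$, compatibly with faces.

\emph{Step 2: the functor.} Let $\pr:Y_k\times F^d\to Y_k$ be the projection, and let $\pr_\#$ be left adjoint to $\pr^*$. The assignment
\[
P\mapsto\pi_!\,\ww\,\pr_\#\cF_P
\]
is a covariant functor on the category of simplices and face inclusions. It is compatible with stabilization.

The $\infty$-category presented by a semisimplicial set is the localization of its category of simplices at the inclusions that preserve the last vertex \cite[\S7.3]{Cis}, \cite{T16c}. So we must show that our functor inverts these inclusions. For an edge that misses the stop, it must also invert the inclusion of the first vertex.

Let $\cG\in\Sh^{\fg_k}(Y_k)$, and let $\cH$ be the pushforward to $F^d$ of $\mathcal{H}om(\cF_P,\pr^*\cG)$. Its global sections are $\hom(\pr_\#\cF_P,\cG)$. The microsupports of $\cF_P$ and $\pr^*\cG$ are disjoint, because $\tau\neq0$ at points of $\del_\infty P$ over the stop. By \cite[Propositions 5.4.14 and 5.4.4]{KS},
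\begin{equation}\label{eq:estimate}
\begin{gathered}
\text{each nonzero covector in the microsupport of $\cH$ is a positive}\\
\text{multiple of $\tau$ at some point of $\del_\infty P$ over the stop.}
\end{gathered}
\end{equation}
In particular, these covectors have nonnegative components. By the microlocal Morse lemma, sections of $\cH$ restrict isomorphically to the corner where all $t_i\gg0$. That corner is the last vertex. If an edge misses the stop, then $\cH$ is locally constant. This defines $\Phi$.

\emph{Step 3: saucers.} Let $P$ be the suspension of a chain of saucers. The constant sheaf between the two sheets of its front has the required microsupport. On the upper sheet it microlocalizes to the unit section, and $P$ retracts onto that sheet. So
\[
\cF_P=[\,g_-^{(d)}-e,\ g_+^{(d)}+e).
\]
This sheaf maps to the pullback of the sheaf of the last vertex, naturally in the chain. Together with Step~1, this gives the stated formula.

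\emph{Step 4: exactness.} We first check that $\Phi$ takes a split square of fillings to a pushout. Let $P$ be the suspension over $F^2$. The simplices of the square are pulled back from $P$. So its image is the square formed by $\pi_!\ww\pr_\#$ of the restrictions of $\cF_P$ to the initial vertex, to the two initial edges, and to all of $F^2$.

By \eqref{eq:estimate}, the microsupport of $\cH$ lies in the two coordinate half-axes. The union of the two initial collars can be expanded to all of $F^2$ through open sets whose outward conormals have both components positive. By the microlocal Morse lemma, sections of $\cH$ on $F^2$ agree with sections on that union. This is the pushout condition.

Next, consider the line $i\RR\subset\CC$. Rotate one of its ends clockwise across the real axis, and independently do the same to the other end, correcting the primitive by compactly supported changes. This gives a two-parameter family of curves $\Gamma$. For any filling $L$, the family $L\otimes\Gamma$ is split. At two of its corners both ends of the curve lie on the same side of the real axis. There the curve can be isotoped off the real axis, so these corners are zero objects.

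By Lemma~\ref{lem:split}, this square is the suspension square of $L$, and we have just seen that $\Phi$ takes it to a pushout. Also $\Phi(\emptyset)=0$. A functor between stable $\infty$-categories that preserves zero objects and suspension squares is exact \cite[Proposition~1.4.2.13]{HA}.
\end{proof}

\section{The proof of Theorem~\ref{thm:sheaves}}

We will use the following observation twice.

\begin{lemma}\label{lem:formal}
Suppose an exact functor $\Phi$ between stable $\infty$-categories detects zero objects and is surjective on $\pi_0\End(L)$ for every $L$. Then it is fully faithful.
\end{lemma}

\begin{proof}
Applying the hypothesis to direct sums shows that $\Phi$ is full on homotopy categories. Let $f:K\to L$ satisfy $\Phi f=0$, and let $i:C\to K$ be its fiber. Then $\Phi i$ has a section, which we write as $\Phi j$. The map $ij$ has zero cofiber, so it is invertible. Since $fij=0$, we get $f=0$. Shifting gives the result on all homotopy groups.
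\end{proof}

\subsection{A cosheaf of cobordisms}
In this subsection and the next, branes are framed. Fix a contactomorphism $\phi$ of $V_k$ as in Proposition~\ref{prop:standard}, and put $\fh=\phi^{-1}(\fg_k)$. We omit $\phi$ from the notation for saucers. We use the equivalence $\pi_!\phi_*:\cT_\fh\simeq\cT_\fg$ to regard $\Phi$ as a functor to $\cT_\fh$, and we extend it to $\Ind\lag$ by colimits.

Fix a profile $H$, and let $W=\{h>0\}$. Fix $0\le b\in C_c^\infty(W)$ such that $(-b,-b)$ is admissible. The upper sheet of $S_H(-b,-b)$ is the graph of $\ell=e-b$. Let
\[
j:Y'=\{(x,z):x\in W,\ z>\ell(x)\}\hookrightarrow Y_k
\]
be the region above it. Call $0\le g\in C_c^\infty(W)$ \emph{admissible} if $(-b,g-b)$ is admissible, and put
\[
\psi(g)=\cofib\bigl(S_H(-b,-b)\to S_H(-b,g-b)\bigr).
\]
By Proposition~\ref{prop:Phi}, $\Phi\psi(g)\simeq\ww[\ell,\ell+g)$, naturally in $g$.

\begin{lemma}\label{lem:Psi}
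There are a colimit-preserving functor $\Psi:\Sh^\fh(Y')\to\Ind\lag$ and a natural transformation $\ww j_!\to\Phi\Psi$ with the following property. Suppose $g\le g'$ are admissible and $g>0$ on $\supp(g'-g)$. Then
\[
\Psi\,\ww[\ell+g,\ell+g')\simeq\cofib\bigl(\psi(g)\to\psi(g')\bigr),
\]
and on this object the natural transformation is the equivalence given by Proposition~\ref{prop:Phi}.
\end{lemma}

\begin{proof}
\emph{Step 1: extending $\psi$.} Let $g:W\to[0,\infty]$ be lower semicontinuous. For compactly supported $g'$, write $g'\ll g$ if $g'<g$ on $\supp g'$. By observation (c) of Section~\ref{sec:saucers}, the admissible functions $g'\ll g$ form a filtered poset with supremum $g$. Put
\[
\overline\psi(g)=\colim_{g'\ll g}\psi(g')\in\Ind\lag .
\]
Then $\overline\psi(0)=0$. By compactness of supports, $\overline\psi$ takes directed suprema to colimits.

If $g$ is admissible, then $\overline\psi(g)\simeq\psi(g)$. To see this, choose smooth nondecreasing functions $\chi_n$ on $[0,\infty)$ that vanish near $0$ and increase to the identity. We ask that $\chi_n(s)<s$ for $s>0$, that $\chi_n'\le1$, and that $\chi_n'\to1$ locally uniformly on $(0,\infty)$. The functions $\chi_n\circ g$ are cofinal among those that are $\ll g$. They converge to $g$ in $C^1$, since $dg$ vanishes where $g$ does. So for large $n$, the segment from $\chi_n\circ g$ to $g$ consists of admissible functions. Now apply (L2).

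\emph{Step 2: the Mayer--Vietoris property.} We claim that $\overline\psi$ takes
\[
\bigl(\min(g,g'),\ g,\ g',\ \max(g,g')\bigr)
\]
to a pushout square. By Step~1, we may assume that $g$ and $g'$ are continuous and compactly supported. For $\epsilon>0$, let $g_0,a,a'\geq0$ be close smooth approximations to
\[
(\min(g,g')-\epsilon)_+,\qquad(g-g'-2\epsilon)_+,\qquad(g'-g-2\epsilon)_+,
\]
with approximately the same supports. Then $a$ and $a'$ have disjoint supports. The four functions
\[
g_0,\qquad g_0+a,\qquad g_0+a',\qquad g_0+a+a'
\]
are $\ll$ the four given functions, and they lie within $4\epsilon$ of them. By (c), we may take the first three to be admissible. The fourth is then admissible too, since it agrees locally with the second or the third.

By (b) and Lemma~\ref{lem:split}, $\psi$ takes these four functions to a pushout. Let $\epsilon$ tend to $0$ rapidly. We get an increasing sequence of such squares, cofinal at each vertex. This proves the claim.

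So $\overline\psi$ is a cosheaf on the lattice of open sets $\{\ell<z<\ell+g\}$.

\emph{Step 3: the functor on all sheaves.} Identify $Y'$ with $W\times(0,\infty)$ using $z-\ell$. To an open set $U\subset W$ and an interval $(s,t)$, assign $\overline\psi(t\cdot1_U)$. This is a cosheaf in $U$, by Step~2. It is also a cosheaf in the interval, because it depends only on the right endpoint and is continuous from the left. It therefore extends to a colimit-preserving functor
\[
\Psi:\Sh(Y')=\Sh(W)\otimes\Sh((0,\infty))\to\Ind\lag .
\]
The boxes $U\times(0,t)$ form a basis, closed under intersection, for the lattice of Step~2. Hence
\[
\Psi\bigl(\SS_{\{\ell<z<\ell+g\}}\bigr)\simeq\overline\psi(g)
\]
for all $g$. Taking cofibers gives the stated formula.

\emph{Step 4: lenses.} Let $[\ell+g,\ell+g+a)$ be a smooth lens in $Y'$ that avoids $\fh$. We may take $g\geq0$ to be compactly supported, and positive on $\supp a$. Choose admissible $g_n\ll g$ increasing to $g$ in $C^1$. For large $n$ and all $s\in[0,1]$, the function $g_n+sa$ is admissible. Indeed, over $\supp a$ its jet is close to the lens, and elsewhere it equals $g_n$.

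So $\psi(g_n)\to\psi(g_n+a)$ is an equivalence. Passing to the colimit, so is $\overline\psi(g)\to\overline\psi(g+a)$. Thus $\Psi$ kills the lens. By (S1), $\Psi$ factors through $\ww:\Sh(Y')\to\Sh^\fh(Y')$.

\emph{Step 5: the natural transformation.} The functor $\Phi\Psi$ takes the box $U\times(s,t)$ to $\ww\,\SS_{U\times[0,t)}$. The open inclusions $(s,t)\subset[0,t)$ define the transformation $\ww j_!\to\Phi\Psi$. On $\SS_{\{\ell<z<\ell+g\}}$, its cofiber is $\ww$ of the constant sheaf on the graph of $\ell$ over $\{g>0\}$. This is the same for $g$ and $g'$ when $g>0$ on $\supp(g'-g)$. The last assertion follows.
\end{proof}

\subsection{Framed branes}
Let $L$ be a framed brane. By Proposition~\ref{prop:standard}, we may assume that $L=S_H(0,a)$ in suitable coordinates, where $H$ is any thin profile that is positive on $\supp a$.

For thin $H$, the maps
\[
[-e,a+e)\leftarrow[-e,a)\to[0,a)
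\]
have cones that are lenses avoiding $\fh$. They give an equivalence
\begin{equation}\label{eq:ident}
\Phi(L)\simeq\ww[0,a).
\end{equation}
The same maps are defined over the cobordism from $S_H(0,a)$ to $S_{H'}(0,a)$. So \eqref{eq:ident} does not depend on $H$. By Lemma~\ref{lem:generic}, $\Phi(L)$ is compact.

Let $v$ be an endomorphism of $\ww[0,a)$. Exhaust $Y_k$ by relatively compact open sets $Y^i$. The category $\Sh^\fh(Y_k)$ is the limit of the $\Sh^\fh(Y^i)$, along restriction functors that preserve colimits. It is therefore also their colimit along the left adjoints, and maps out of a compact object are computed by the corresponding filtered colimit. The object $\ww[0,a)$ is compact in each $\Sh^\fh(Y^i)$ for large $i$, by the proof of Lemma~\ref{lem:generic}. So $v$ comes from some $\Sh^\fh(Y^i)$. Likewise, if $\ww[0,a)$ is zero, it is already zero in some $\Sh^\fh(Y^i)$.

Choose a thin profile $H$ such that $W=\{h>0\}$ contains the closure of the projection of $Y^i$. Then choose $b$ positive on $\supp a$ and so large that $Y^i\subset Y'$. By (c), we may assume that $(-b,-b)$ is admissible. Since $H$ is thin, the lens lemma (S1) gives $\ww[0,a)\simeq\ww[e,e+a)$ in $\Sh^\fh(Y')$. Applying Lemma~\ref{lem:Psi} to $b\le b+a$, we get
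\begin{align*}
\Psi\,\ww[0,a)&\simeq\cofib\bigl(S_H(-b,0)\to S_H(-b,a)\bigr)\\
&\simeq\cofib\bigl(S_H(0,0)\to S_H(0,a)\bigr)\;\simeq\;L .
\end{align*}
The second equivalence comes from (b) and Lemma~\ref{lem:split}, since the two moves act on different sheets. The third holds because $S_H(0,0)$ is a zero object.

These equivalences come from the poset of saucers, so $\Phi$ takes them to the evident maps of sheaves. Hence the natural transformation of Lemma~\ref{lem:Psi} is inverse to \eqref{eq:ident} on this object. By naturality, the endomorphism $\Psi(v)$ of $L$ is a preimage of $v$. Moreover, if $\Phi(L)=0$, then $L\simeq\Psi(0)=0$.

By Lemma~\ref{lem:formal}, $\Phi$ is fully faithful. Its image consists of compact objects. It contains the generators $\ww[f,g)$ of Lemma~\ref{lem:generic}, since these are the images of the thin saucers $S_H(0,g-f)$ sheared by $f$. Therefore
\[
\Ind\lag^{\mathrm{fr}}\simeq\cT_\fg .
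\]

\subsection{Other brane conventions}
Let $\cB$ be any space over $U/O$. The category $\lag^\cB$ depends on $\cB$ by exact functors, since changing the structure commutes with the construction in (L3). It takes weak equivalences to equivalences, since lifts of Gauss maps extend along trivial fibrations. Consider
\[
\Theta:\cE=\colim_{y\in\cB}\lag^{\{y\}}\longrightarrow\lag^\cB,
\]
where the colimit is taken in small stable $\infty$-categories. Each $\lag^{\{y\}}$ is equivalent to the framed category, because $U/O$ is connected. By the framed case and the naturality of $\Phi$, the composite $\Phi\Theta$ induces an equivalence
\[
\Ind\cE\simeq\cT_\fg\otimes\cR(\cB).
\]

\begin{lemma}\label{lem:Theta}
The functor $\Theta$ is essentially surjective.
\end{lemma}

\begin{proof}
Write a given object as $L\simeq\phi(S_H(0,a))$, using Proposition~\ref{prop:standard}. The brane structure on the zero section is a map $W\to\cB$ over $U/O$. A saucer over an open set $U\subset W$ has a canonical lift of its Gauss map to $U$, and this lift induces its $\cB$-structure.

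Triangulate $W$. Choose a partition of unity $\{\chi_\sigma\}$, indexed by the simplices, and subordinate to the open stars of their barycenters in the barycentric subdivision. Then $\chi_\sigma$ and $\chi_{\sigma'}$ have disjoint supports unless one simplex is a face of the other. Let $I$ be the poset of simplices of a finite subcomplex containing every $\sigma$ with $\chi_\sigma a\ne0$. For a subcomplex $K\subset I$, put
\[
g_K=\sum_{\sigma\in K}\chi_\sigma a .
\]
By (c), after multiplying the summands by functions close to $1$, we may assume that every $j^1g_K$ misses $\fh$. This does not change $L$. Take $H$ thin.

If $K$ and $K'$ are subcomplexes, then $g_K-g_{K\cap K'}$ and $g_{K'}-g_{K\cap K'}$ have disjoint supports. By (b) and Lemma~\ref{lem:split}, the functor $K\mapsto S_H(0,g_K)$ takes unions to pushouts. It takes the empty complex to zero. Writing $g_\sigma$ for the function of the closed simplex $\sigma$, we conclude that
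\[
L\simeq\colim_{\sigma\in I}S_H(0,g_\sigma).
\]

Let $U_\sigma$ be the union of the open stars of the barycenters of the faces of $\sigma$. It is contractible, it increases with $\sigma$, and it contains $\supp g_\sigma$. Choose profiles $H_\sigma$, strictly increasing in $\sigma$, with
\[
\supp g_\sigma\subset\{h_\sigma>0\},\qquad\{h_\sigma\geq0\}\subset U_\sigma .
\]
Enlarge $H$ so that it exceeds all of them, and make all these profiles thin. By Section~\ref{sec:saucers}, our diagram is equivalent to the diagram $\sigma\mapsto S_{H_\sigma}(0,g_\sigma)$.

The restriction of this diagram to $I_{\le\sigma}$ factors through $\lag^{U_\sigma}$, compatibly as $\sigma$ varies. The poset $I$ is the colimit of the posets $I_{\le\sigma}$. So the diagram lifts to $\colim_\sigma\lag^{U_\sigma}$. Since each $U_\sigma$ is contractible, it lifts further to $\cE$. The functor $\Theta$ takes the colimit of the lifted diagram to $L$.
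\end{proof}

Since $\Phi\Theta$ is fully faithful and $\Theta$ is essentially surjective, $\Phi$ satisfies the hypotheses of Lemma~\ref{lem:formal}. So $\Phi$ is fully faithful. It has the same image as $\Phi\Theta$, and this image is a set of compact generators. This proves Theorem~\ref{thm:sheaves}.\qed

\section{Proof of Theorem~\ref{thm:main}}

For $M=pt$, take $B=pt$ and $\fg=\{0\}$. Then $\cT_\fg$ is the category of spectra, with unit $\SS_{[0,\infty)}$. The point is equivalent to the curve $\gamma$, whose image under $\Phi$ is $\ww[-c,c)=\SS_{[0,\infty)}$ for some $c>0$. So $\cL^\cB\simeq R^\cB$ by Theorem~\ref{thm:sheaves}. For general $M$, the same theorem makes $\Ind\lag$ linear over $R^\cB$, and finite $R^\cB$-modules preserve $\lag$. This proves part (1).

Theorem~\ref{thm:sheaves} also gives
\[
(\Ind\lag^\cB)\otimes_{R^\cB}H\ZZ\simeq\cT_\fg\otimes H\ZZ .
\]
The right side is the category $\cT_\fg$ formed with sheaves of $\ZZ$-modules, since microsupport depends only on the underlying sheaf of spectra. We use these coefficients from now on. We cannot yet apply \cite{GPS3}, because $\fg$ is not closed in $S^*Y$. We first replace it by a compact stop.

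\subsection{Making the stop compact}

\begin{lemma}\label{lem:invariance}
Let $O\subset V$ be open.
\begin{enumerate}
\item Suppose $K\subset V$ is closed and is a finite union of submanifolds of dimension less than $\dim B$. Then $\cD(O\setminus K)=\cD(O)$.
\item Let $\iota_s:O\to V$ be an isotopy of contact embeddings, starting at the inclusion. There is an equivalence $\cD(O)\simeq\cD(\iota_1O)$ that takes $\cD(O')$ to $\cD(\iota_1O')$ for every open $O'\subset O$.
\end{enumerate}
\end{lemma}

\begin{proof}
The jets swept out by a lens form a family of dimension $\dim B+1$ in a manifold of dimension $2\dim B+1$. So a generic lens misses $K$, and (1) follows from (S1).

For (2), exhaust $O$ by relatively compact open sets $O_i$. Cut off $\iota_s$ to obtain compactly supported isotopies $\phi^i_s$ that agree with $\iota_s$ near $\overline{O_i}$. The isotopy $(\phi_s^i)^{-1}\phi_s^{i+1}$ has Hamiltonian vanishing near $\overline{O_i}$. Objects of $\cD(O_i)$ have microsupport in $\overline{O_i}$, so by (S3) this isotopy acts on $\cD(O_i)$ as the identity. The equivalences $\phi^i_{1*}:\cD(O_i)\simeq\cD(\iota_1O_i)$ are therefore compatible.

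By (S1), the subcategories $\cD(O_i)$ generate $\cD(O)$. Their inclusions have colimit-preserving right adjoints, so $\cD(O)$ is their colimit. Passing to the colimit proves (2).
\end{proof}

Let $\fs\subset\Sigma=\del_\infty(X\times\CC)$ be the stop $\del_\infty\Lambda_{N+1}$. Use the chart of Lemma~\ref{lem:flow}(3) to identify $V$ with $\Sigma\setminus(\fc\times\{-1\})$. Rotating the factor $\CC$ by $\pi/2$ takes $\fs$ to a compact subset $\fg'\subset V$.

The rotations preserve $\Sigma\setminus(\fc\times S^1)=V\setminus(\fc\times\RR)$. The set $\fc\times\RR$ has dimension at most $m+1$, which is less than $\dim B=m+N$. So both parts of Lemma~\ref{lem:invariance} apply, and they give
\[
\cT_\fg=\cD(V)/\cD(V\setminus\fg)\;\simeq\;\cD(V)/\cD(V\setminus\fg')=\cT_{\fg'} .
\]

\begin{lemma}\label{lem:compact}
The category $\cT_{\fg'}$ consists exactly of the compactly supported sheaves on $Y$ with microsupport in $\fg'$.
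\end{lemma}

\begin{proof}
Such sheaves lie in $\cT_{\fg'}$ by (S2). Conversely, let $\cF\in\cT_{\fg'}$. For $z\ll0$, the microsupport of $\cF$ lies in $\{\zeta=0\}$. So $\cF$ is constant in $z$ there, and by (S2) it vanishes there.

Let $T_s$ be translation in $z$. Given $c>0$, choose a compactly supported contact isotopy $\phi_s$ of $V$ that agrees with $T_s$ near $\fg'$ for $0\le s\le c$. By (S4), the family $T_{-s*}\phi_{s*}\cF$ is constant. Hence $T_{c*}\cF\simeq\phi_{c*}\cF$.

Since $\phi_c$ is the identity near $\{\zeta=0\}\subset S^*Y$, the part of the microsupport of $\cF$ in $\{\zeta=0\}$ is invariant under translation. It is empty for $z\ll0$, so it is empty. Thus $\cF$ has microsupport in $\fg'$. It is then locally constant outside a compact set with connected complement, and so it vanishes there.
\end{proof}

\subsection{Passing to the Fukaya category}
The set $\fs$ is subanalytic and isotropic. Near $\fs$, approximate the chart by an analytic map, and correct it to a contact map by Gray's theorem, which preserves analyticity. After this small contact isotopy, $\fg'$ is subanalytic.

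By \cite[Theorem~1.1]{GPS3}, the category of sheaves on $Y$ with microsupport in $\fg'$ is equivalent to
\[
\Ind\operatorname{Tw}\cW(T^*Y,-\fg'),
\]
where $\cW$ is graded and oriented by the cotangent polarization. Cotangent fibers correspond to corepresentatives of stalks, and linking disks to corepresentatives of microstalks. The antipodal map takes $V\subset S^*Y$ to $\{\zeta<0\}$, where the contact form is $\lambda-dz$, as in Section~3.

By Lemma~\ref{lem:compact}, $\cT_{\fg'}$ is the right orthogonal of a cotangent fiber over a distant point. So it is the quotient by that fiber. Regard $T^*Y$ as the sector $T^*(\overline B\times[-1,1])$. This sector is its convex completion, stopped along the Legendrian $\del(\overline B\times[-1,1])$, and the distant fiber is the linking disk of that Legendrian. By stop removal~\cite{GPS2}, the quotient is $\Ind\operatorname{Tw}\cW$ of the convex completion, stopped along $-\fg'$ alone.

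By Lemma~\ref{lem:cotangent}, the convex completion is Liouville homotopic to $X\times\CC$, compatibly with polarizations. A compact subset of $V$ now embeds in $\Sigma$ in two ways: by the chart of Lemma~\ref{lem:flow}, and through $\{\zeta<0\}\subset S^*Y$. Near $\fc\times\{0\}$, each embedding is a standard neighborhood of a page $X^o\times\{\mathrm{pt}\}$. The dilation $Z+z\del_z$ contracts every compact set toward $\fc\times\{0\}$, so the two embeddings are isotopic. The stop is therefore contact isotopic to $\fs$.

The K\"unneth functor $\cW(M,\ff)\to\cW(M_{N+1},\fs)$ is fully faithful. It takes cocores and linking disks to the linking disks of $\fs$, and these generate \cite{GPS2}. Altogether,
\begin{equation}\label{eq:final}
(\Ind\lag^\cB_\Lambda(M))\otimes_{\cL^\cB}H\ZZ\;\simeq\;\Ind\operatorname{Tw}\cW(M,\ff).
\end{equation}

It remains to follow the generators. Let $D$ be a cocore or a linking disk in $M$. Its stabilization in $X\times\CC$ is a linking disk of $\fs$, at a smooth Legendrian point of $\fg$ \cite[\S3]{T18}. Apply a contact isotopy that makes $\fg$ a graph near that point. The linking disk is then a small saucer whose upper sheet has been pushed across $\fg$ once, transversally. By Proposition~\ref{prop:Phi}, $\Phi(D)$ corepresents a microstalk at that point, up to a shift.

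The equivalences of Lemma~\ref{lem:invariance} are induced by contact isotopies, so they preserve microstalks up to shift. Hence \eqref{eq:final} takes $D$ to a shift of $D$. The cocores and linking disks generate $\lag^\cB_\Lambda(M)$ by \cite{T18}, and they generate $\operatorname{Tw}\cW(M,\ff)$ by \cite{GPS2}. So \eqref{eq:final} restricts to the equivalence asserted in part (2).\qed

\end{document}
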